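\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\W}{\mathcal{W}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\CP}{\mathbb{C}P}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}

\begin{document}

\title[Optimal bounds for the Weyl functional]{Optimal lower bounds for the Weyl functional on 4-manifolds of positive Yamabe invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that
$$\int_M|W^+_g|^2d\mu_g\geq 2\pi^2(2\chi(M)+3\tau(M))-\frac{16\pi^2}{3|\pi_1(M)|}$$
for every metric $g$ of positive scalar curvature on a closed oriented 4-manifold $M$ which is neither diffeomorphic to $S^4$ nor homeomorphic to $\CP^2$. This lowers the constant $8\pi^2$ in Sung's inequality to its optimal value, which is attained by $S^2\times S^2$ and two of its quotients. If only $S^4$ is excluded, the optimal constant is $6\pi^2$, which answers a question of Lai.

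The main step is a version of Gursky's inequality which improves as $b_2^+(M)$ grows. As an application, $S^4$, $\CP^2$ and $S^2\times S^2$ have the three largest volumes among Einstein 4-manifolds with $\Ric_g=3g$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and statement of main results}

Let $(M,g)$ be a smooth closed connected oriented Riemannian 4-manifold. Its curvature tensor consists of the scalar curvature $s_g$, the trace-free Ricci tensor $\mathring r_g$, and the two halves $W_g^\pm$ of the Weyl tensor. We view $W_g^\pm$ as endomorphisms of $\Lambda^\pm$ with the Hilbert--Schmidt norm, and consider the conformal invariants
$$\W_\pm(M,[g]):=\int_M|W^\pm_g|^2d\mu_g,\qquad \W:=\W_++\W_-,$$
$$Y(M,[g]):=\inf_{f\in L^2_1(M)-\{0\}}\frac{\int_M(6|df|^2+s_gf^2)\,d\mu_g}{(\int_Mf^4d\mu_g)^{1/2}}.$$
Since $\W_+-\W_-=12\pi^2\tau(M)$, a bound for $\W_+$ is also a bound for the Weyl functional $\W$. The Chern--Gauss--Bonnet and signature formulas show that
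\begin{equation}\label{defD}
\D(M,[g]):=2\pi^2(2\chi(M)+3\tau(M))-\W_+(M,[g])
\end{equation}
satisfies
\begin{equation}\label{GB}
\D(M,[g])=\int_M\Big(\frac{s_g^2}{48}-\frac{|\mathring r_g|^2}{4}\Big)d\mu_g=4\pi^2\chi(M)-\frac12\W(M,[g]).
\end{equation}
Thus $\D$ is half of the total $Q$-curvature. It does not depend on the orientation, and it is multiplicative under finite coverings. Evaluating it on a Yamabe metric \cite{LP} gives
\begin{equation}\label{DY}
\D(M,[g])\leq \frac{1}{48}Y(M,[g])^2.
\end{equation}
Its values on $S^4$, $\CP^2$ and $S^2\times S^2$ with their standard Einstein metrics are $8\pi^2$, $6\pi^2$ and $\frac{16}{3}\pi^2$.

For a positive Yamabe constant the following lower bounds of the Weyl functional are known.

\begin{Theorem}[Chang--Gursky--Yang \cite{CGY1,CGY2}]\label{thCGY}
Suppose that $Y(M,[g])>0$.
\begin{description}
\item[(i)] If $\D(M,[g])>0$, then $[g]$ contains a metric of positive Ricci curvature. In particular $\pi_1(M)$ is finite.
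\item[(ii)] If $\W(M,[g])<4\pi^2\chi(M)$, then the oriented manifold $M$ is diffeomorphic to $S^4$.
\end{description}
\end{Theorem}

\begin{Theorem}[Gursky \cite{Gur1,Gur3}]\label{thGur}
Suppose that $Y(M,[g])>0$, and that either $b_2^+(M)>0$, or $\delta_gW^+_g=0$ and $W_g^+\not\equiv0$. Then
$$\W_+(M,[g])\geq\frac{4\pi^2}{3}(2\chi(M)+3\tau(M)).$$
When $b_2^+(M)>0$, equality holds iff $[g]$ contains a K\"ahler--Einstein metric compatible with the orientation.
\end{Theorem}

\begin{Theorem}[Sung \cite{Sung}]\label{thSung}
If $Y(M,[g])\geq0$ and $\pi_1(M)$ is finite, then
$$\W_+(M,[g])\geq2\pi^2(2\chi(M)+3\tau(M))-\frac{8\pi^2}{|\pi_1(M)|},$$
with equality only for the conformal class of the round $S^4$.
\end{Theorem}

We agree that $1/|\pi_1(M)|=0$ if $\pi_1(M)$ is infinite. Sung also treated infinite groups with subgroups of arbitrarily large finite index, and Theorem \ref{thCGY} (i) gives the inequality for every infinite group.

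Theorem \ref{thSung} is the bound $\D\leq8\pi^2$ of \cite{Gur2} applied to the universal cover, so its constant comes from the sphere. One expects a smaller constant on all other manifolds. Chang, Qing and Yang \cite{CQY} found such a gap for Bach-flat metrics with bounded $\W$. Recently Lai \cite[Theorem 5.3]{Lai} showed, by an argument by contradiction, that $\D\leq 8\pi^2-\delta$ for some universal $\delta>0$ unless $M$ is diffeomorphic to $S^4$, and asked for the optimal constant \cite[Question 5.4]{Lai}. Our first result determines this constant and also the next one.

\begin{Theorem}\label{thA}
Let $(M,g)$ be a smooth closed connected oriented Riemannian 4-manifold with $Y(M,[g])\geq0$, which is not diffeomorphic to $S^4$.
\begin{description}
\item[(i)] We have
$$\W_+(M,[g])\geq2\pi^2(2\chi(M)+3\tau(M))-\frac{6\pi^2}{|\pi_1(M)|}.$$
For finite $\pi_1(M)$, equality holds iff $(M,g)$ is conformal to $\CP^2$ with the Fubini--Study metric and either orientation.
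\item[(ii)] If moreover $M$ is not homeomorphic to $\CP^2$, then
$$\W_+(M,[g])\geq2\pi^2(2\chi(M)+3\tau(M))-\frac{16\pi^2}{3|\pi_1(M)|}.$$
For finite $\pi_1(M)$, equality holds iff $(M,g)$ is conformal to the product $S^2\times S^2$ of two unit spheres, or to its quotient by $(x,y)\mapsto(-x,-y)$ or by $(x,y)\mapsto(-x,Ry)$, where $R$ is a reflection in a plane.
\end{description}
\end{Theorem}

In particular $\frac{16}3\pi^2$ is the best constant in Theorem \ref{thSung} for manifolds which are not simply connected.

If the universal cover has $\min(b_2^+,b_2^-)\leq1$, Theorem \ref{thA} follows from Theorems \ref{thCGY} and \ref{thGur} by arguments like those of \cite{CGZ}. If $b_2^+=b_2^-\geq2$, however, Theorem \ref{thGur} gives nothing beyond $\D\leq8\pi^2$. Its proof uses only one harmonic form, whatever the value of $b_2^+$. Our second result uses all of them.

\begin{Theorem}\label{thB}
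Let $(M,g)$ be a smooth closed connected oriented Riemannian 4-manifold with $Y(M,[g])>0$.
\begin{description}
\item[(i)] With $n=b_2^+(M)$,
$$\W_+(M,[g])\geq\Big(\frac32n+(2\sqrt3-3)\sqrt n\Big)\D(M,[g]).$$
\item[(ii)] If $b_2^+(M)>0$ or $\pi_1(M)\neq\{1\}$, then
$$\W_+(M,[g])\geq2\pi^2(2\chi(M)+3\tau(M))\Big(1-\frac{2}{3|\pi_1(M)|(1+b_2^+(M))}\Big).$$
For finite $\pi_1(M)$, equality holds iff the universal cover is conformal to a K\"ahler--Einstein surface with its complex orientation.
\end{description}
\end{Theorem}

For a simply connected $M$ with $b_2^+(M)=1$, part (ii) is Gursky's inequality, which we quote and do not reprove. In every other case the coefficient of $2\chi+3\tau$ is larger than his.

To prove (i) we replace the conformal factor by a function with values in positive definite $n\times n$ matrices. Such a function has a matrix-valued scalar curvature, whose $L^2$-norm bounds $n\D$ from above (Lemma \ref{lemmatrix}). We choose the function by solving an elliptic system coupled to a basis of self-dual harmonic forms (Lemma \ref{lemexist}). Two Weitzenb\"ock formulas then bound its scalar curvature by $W^+$ (Lemma \ref{lempoint}).

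The use of a matrix-valued factor was suggested by the ADHM construction \cite{ADHM}. The splitting of a flat connection and the Bochner formula in Lemma \ref{lemmatrix} come from the theory of harmonic maps and metrics \cite{ES,Cor}, and the elliptic system resembles the Poisson and vortex equations on flat bundles \cite{CJY,BLS}. The passage to the universal cover is taken from \cite{Sung}.

Applications to Einstein metrics and orbifolds are given in Section \ref{secapp}.

\section{Proof of Theorem \ref{thA}}

In this section we assume Theorem \ref{thB}, whose proof is independent of it.

\begin{Lemma}\label{lemsc}
Let $(M,g)$ be closed and simply connected with $Y(M,[g])>0$ and $\D(M,[g])\geq\frac{16}{3}\pi^2$. Then one of the following holds.
\begin{description}
\item[(a)] $M$ is diffeomorphic to $S^4$.
\item[(b)] $M$ is homeomorphic to $\CP^2$ and $\D(M,[g])\leq6\pi^2$, with equality iff $(M,g)$ is conformal to the Fubini--Study $\CP^2$.
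\item[(c)] $(M,g)$ is conformal to the standard $S^2\times S^2$.
\end{description}
\end{Lemma}

\begin{proof}
Orient $M$ so that $b_2^+\leq b_2^-$, and note that $2\chi+3\tau=4+5b_2^+-b_2^-$. If $b_2^+\geq1$, Theorem \ref{thB} (ii) gives
$$\D\leq\frac{4\pi^2}{3}\cdot\frac{4+5b_2^+-b_2^-}{1+b_2^+}\leq\frac{16\pi^2}{3}.$$
Both inequalities must be equalities, so $g$ is conformal to a K\"ahler--Einstein metric on a del Pezzo surface of signature $0$. The one-point blow-up of $\CP^2$ has no such metric by Matsushima's theorem \cite[Chapter 11]{Be}. On $\CP^1\times\CP^1$ it is the standard one up to scale and automorphisms \cite{BM}. This is (c).

If $b_2^+=0$, then $\D=2\pi^2(4-b_2^-)-\W_+$, which forces $b_2^-\leq1$. When $b_2^-=0$, (\ref{GB}) gives $\W=16\pi^2-2\D<4\pi^2\chi$, and Theorem \ref{thCGY} (ii) yields (a). When $b_2^-=1$, we have $\D\leq6\pi^2$, and $M$ is homeomorphic to $\CP^2$ by Freedman's theorem \cite{Fr}. If $\D=6\pi^2$, then Theorem \ref{thGur} is an equality for the reversed orientation. So $g$ is conformal to a K\"ahler--Einstein metric on the del Pezzo surface with $b_2=1$, which is the Fubini--Study metric.
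\end{proof}

Let $(M,g)$ be as in Theorem \ref{thA}. By (\ref{defD}) we have to bound $\D(M,[g])$ from above, and we may assume that it is positive. Then $Y(M,[g])>0$ by (\ref{DY}), and $k:=|\pi_1(M)|$ is finite by Theorem \ref{thCGY} (i). The universal cover $(\tilde M,\tilde g)$ has positive Yamabe constant and
$$\D(\tilde M,[\tilde g])=k\,\D(M,[g]).$$
If this number is less than $\frac{16}3\pi^2$, both inequalities hold strictly. Otherwise Lemma \ref{lemsc} applies to $\tilde M$. Since $M$ is oriented and $b_1(M)=0$, we have
$$\chi(\tilde M)=k\chi(M)\geq2k.$$
So $k=1$ in cases (a) and (b). Case (a) is therefore excluded, and case (b) is excluded in (ii). This proves both inequalities and the equality statement of (i). It also shows that equality holds in (ii) exactly when $\tilde M$ is as in (c), and then $k\leq2$.

It remains to find the quotients with $k=2$. The deck involution is conformal for the product metric, hence isometric, because $|W|$ is a nonzero constant. An isometric involution which exchanges the factors has the form $(x,y)\mapsto(Ay,A^{-1}x)$ and has fixed points. So the deck involution is a pair of matrices in $O(3)$, each with square $I$. One of them is $-I$ since the action is free. The other has determinant $-1$ since the orientation is preserved, so it is $-I$ or a reflection. This completes the proof.

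\section{Proof of Theorem \ref{thB}}

Throughout this section we choose $g$ in its conformal class so that $J:=s_g/6$ is positive, and we fix the constants
$$\kappa:=\frac{\sqrt3}{2},\qquad p:=\frac1{2-\kappa}\in\Big(\frac12,1\Big),\qquad\gamma:=1-\frac1{2\kappa}\in(0,1).$$
We write $\Delta=\dv\circ\, d$. The indices $i,j$ refer to an orthonormal frame of $TM$ and are summed when repeated. The measure $d\mu_g$ is omitted from integrals.

Let $\sigma_1,\sigma_2,\sigma_3$ be a local orthonormal frame of $\Lambda^+$. The matrices $(I_a)_{ij}:=\sqrt2(\sigma_a)_{ij}$ act on 1-forms as anticommuting orthogonal complex structures, and we orient the frame so that $I_1I_2=I_3$. Whenever $a,b,c$ occur in the same term, $(a,b,c)$ is a cyclic permutation of $(1,2,3)$, and $\sum_c$ is the sum over these three permutations.

\subsection{Matrix-valued conformal factors}

Let $h$ be a $C^3$ map from $M$ to the positive definite symmetric $n\times n$ matrices. We give the trivial bundle $E=M\times\mathbb R^n$ the metric $\langle v,v'\rangle=v^Th^{-1}v'$, and use Hilbert--Schmidt norms for its endomorphisms. The 1-form
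$$B:=\tfrac12\,dh\,h^{-1}$$
has self-adjoint values, and $\nabla:=d-B$ is a metric connection on $E$. Let $F$ be its curvature. As $\nabla+B$ is flat, the self-adjoint and skew-adjoint parts of its curvature vanish separately:
\begin{equation}\label{flat}
\nabla_iB_j=\nabla_jB_i,\qquad F_{ij}=-[B_i,B_j].
\end{equation}
Define a self-adjoint endomorphism $V$ and skew-adjoint endomorphisms $K_c$ by
\begin{equation}\label{defV}
V:=J-\kappa^{-1}\nabla_iB_i-\kappa^{-2}B_iB_i,\qquad K_c:=(I_c)_{ij}B_iB_j,
\end{equation}
and put $|K|^2:=\sum_c|K_c|^2$. If $n=1$ and $h=f^{2\kappa}$, then $6V=f^2s_{f^2g}$, so $V$ plays the role of the scalar curvature.

In a suitable frame the $K_c$ are, up to sign,
$$[B_1,B_2]+[B_3,B_4],\quad[B_1,B_3]+[B_4,B_2],\quad[B_1,B_4]+[B_2,B_3].$$
The cross terms in $|K|^2$ add up to zero by the Jacobi identity, so that
\begin{equation}\label{normK}
|K|^2=\frac12\sum_{i,j}|[B_i,B_j]|^2.
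\end{equation}

For a positive function $u$, consider the change
\begin{equation}\label{conf}
\hat g=u^2g,\qquad\hat h=u^{-2\kappa}h.
\end{equation}
Then $\hat B=B-\kappa\,d\log u$, and the connection on $\mathrm{End}(E)$ is unchanged. We also have $\hat J=u^{-2}(J-u^{-1}\Delta u)$, and $\dv_{\hat g}\alpha=u^{-4}\dv_g(u^2\alpha)$ for a 1-form $\alpha$. Substitution in (\ref{defV}) gives
\begin{equation}\label{confV}
\hat V=u^{-2}V,\qquad|\hat K|=u^{-2}|K|.
\end{equation}

\begin{Lemma}\label{lemmatrix}
For every such $h$,
$$n\,\D(M,[g])\leq\int_M\Big(\frac34|V|^2-\frac{32}{9}|K|^2\Big).$$
\end{Lemma}

\begin{proof}
Put $\Xi=B/\kappa$ and $\Xi^2=\Xi_i\Xi_i$. Let $A=\frac12(\Ric-Jg)$ be the Schouten tensor, multiplied by the identity of $E$, and set
$$N_{ij}:=\tfrac12(\Xi_i\Xi_j+\Xi_j\Xi_i-\Xi^2g_{ij}),\qquad \mathcal A:=A-\nabla\Xi+N.$$
These are symmetric 2-tensors with self-adjoint values, and $\mathcal A_{ii}=V$. On such tensors define the bilinear form
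$$q(S,S'):=\tr(S_{ii}S'_{jj}-S_{ij}S'_{ij}).$$
The Cauchy--Schwarz inequality gives $q(\mathcal A,\mathcal A)\leq\frac34|V|^2$. We compute the six terms of $\int_Mq(\mathcal A,\mathcal A)$.

By (\ref{GB}) and the Bianchi identity $\dv A=dJ$,
$$\int_Mq(A,A)=n\D,\qquad\int_Mq(A,\nabla\Xi)=0.$$
Using $N_{ii}=-\Xi^2$ we find pointwise
\begin{align*}
2q(A,N)&=-\Ric_{ij}\tr(\Xi_i\Xi_j),\\
2q(\nabla\Xi,N)&=-\nabla_i\tr(\Xi_i\Xi^2),\\
q(N,N)&=\tfrac12\tr(\Xi_i\Xi_i\Xi_j\Xi_j-\Xi_i\Xi_j\Xi_i\Xi_j)=\tfrac14\sum_{i,j}|[\Xi_i,\Xi_j]|^2.
\end{align*}
Finally, integration by parts and (\ref{flat}) give
\begin{align*}
\int_Mq(\nabla\Xi,\nabla\Xi)&=\int_M\tr\big(\Xi_j(\nabla_i\nabla_j\Xi_i-\nabla_j\nabla_i\Xi_i)\big)\\
&=\int_M\Big(\Ric_{ij}\tr(\Xi_i\Xi_j)+\tr(F_{ij}[\Xi_i,\Xi_j])\Big)\\
&=\int_M\Big(\Ric_{ij}\tr(\Xi_i\Xi_j)+\kappa^2\sum_{i,j}|[\Xi_i,\Xi_j]|^2\Big).
\end{align*}
The Ricci terms cancel in the sum, and we obtain
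$$\int_Mq(\mathcal A,\mathcal A)=n\D+\Big(\kappa^2+\frac14\Big)\int_M\sum_{i,j}|[\Xi_i,\Xi_j]|^2.$$
The lemma follows from (\ref{normK}), since $2(\kappa^2+\frac14)\kappa^{-4}=\frac{32}9$.
\end{proof}

\subsection{Existence lemma}

Suppose that $n=b_2^+(M)\geq1$, and let $\omega^1,\dots,\omega^n$ be a basis of the self-dual harmonic 2-forms. We regard it as a single section
$$\omega=\sum_a\sigma_a\otimes\omega_a$$
of $\Lambda^+\otimes E$. If $\Omega$ is the $n\times n$ matrix of pointwise inner products $\langle\omega^k,\omega^l\rangle_g$, then $|\omega|^2=\tr(h^{-1}\Omega)$. For $v\in E$, let $v\otimes v$ denote the endomorphism $\langle v,\cdot\rangle v$.

\begin{Lemma}\label{lemexist}
There is a positive definite $h$ of class $C^3$, smooth where $\omega\neq0$, such that
\begin{equation}\label{vortex}
V=|\omega|^{2p-2}\sum_a\omega_a\otimes\omega_a,
\end{equation}
the right side being $0$ where $\omega=0$.
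\end{Lemma}

\begin{proof}
Write $H=h^{-1}$. Since $\nabla_iB_i=\frac12(\Delta h)H-2B_iB_i$, equation (\ref{vortex}) multiplied on the right by $2\kappa h$ is the case $t=1$ of
\begin{equation}\label{homotopy}
-\Delta h+t\gamma\,\partial_ih\,H\,\partial_ih+2\kappa Jh=R_t,
\end{equation}
where
$$R_t:=2\kappa t\,(\tr H\Omega)^{p-1}\Omega+(1-t)I\geq0.$$
The first term of $R_t$ is homogeneous of degree $2p>1$ in $\omega$, so it is a $C^{1,\alpha}$ function of the point and of $h$, for some $\alpha>0$. By elliptic regularity every positive definite $C^1$ solution is of class $C^{3,\alpha}$, and is smooth where $\omega\neq0$. We prove a priori estimates, with constants $C$ independent of $t\in[0,1]$ and of the solution.

\medskip
\noindent\emph{Upper bound.} At a maximum point of $\tr h$, the inequality $\tr H\Omega\geq\tr\Omega/\tr h$ and $p<1$ give
$$2\kappa J\tr h\leq\tr R_t\leq2\kappa(\tr h)^{1-p}(\tr\Omega)^p+n.$$
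Hence $\tr h\leq C$.

\medskip
\noindent\emph{Lower bound.} Put $\ell:=|H^{1/2}dh\,H^{1/2}|$, with the Euclidean matrix norm. From (\ref{homotopy}),
\begin{align}
\Delta\log\det h&=-(1-t\gamma)\ell^2+2\kappa nJ-\tr HR_t,\label{logdet}\\
\Delta H&=(2-t\gamma)\,\partial_iH\,h\,\partial_iH-2\kappa JH+HR_tH.\label{inverse}
\end{align}
Integrating (\ref{logdet}) we get
\begin{equation}\label{energy}
\int_M\ell^2+\int_M\tr HR_t\leq C.
\end{equation}
Since $|d\tr H|^2\leq\tr H\cdot\tr(\partial_iH\,h\,\partial_iH)$, (\ref{inverse}) implies that $f_0:=\log\tr H$ satisfies $\Delta f_0\geq-2\kappa J$. By Green's representation formula \cite[Chapter 4]{Au},
\begin{equation}\label{supmean}
\max f_0\leq\bar f_0+C,
\end{equation}
where a bar denotes the mean value. The same formula gives
$$|f(y)-\bar f|\leq C\int_M\ell(x)\,\mathrm{dist}(x,y)^{-3}d\mu_g(x)$$
for every $C^1$ function $f$ with $|df|\leq\ell$. The right side has bounded integral in $y$ by (\ref{energy}). So there is one point $y_0$ at which
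\begin{equation}\label{goodpoint}
|f(y_0)-\bar f|\leq C\quad\text{for all such } f.
\end{equation}
This applies to $f_0$, and to $f_v:=\log(v^Thv)$ for each Euclidean unit vector $v$.

By the linear independence of the $\omega^k$ and the compactness of the unit sphere, there is $\delta>0$ such that $\{v^T\Omega v\geq\delta\}$ has volume at least $\delta$ for every $v$. By (\ref{energy}) and the Poincar\'e inequality, $f_v\leq\bar f_v+C$ outside a set of volume $\delta/2$. Moreover $H\geq e^{-f_v}vv^T$, so that
$$\tr HR_t\geq2\kappa t\,e^{-pf_v}(v^T\Omega v)^p+(1-t)e^{-f_v}.$$
Now (\ref{energy}) forces $\bar f_v\geq-C$ for all $v$. By (\ref{goodpoint}) we get first $h(y_0)\geq C^{-1}I$ and then $\bar f_0\leq C$. By (\ref{supmean}), $h\geq C^{-1}I$ on $M$.

\medskip
\noindent\emph{Gradient bound.} Suppose that $\max|dh|\to\infty$ along a sequence of solutions. Rescale $g$ so that this maximum becomes $1$. The rescaled solutions have bounded Laplacian, so a subsequence, centered at maximum points, converges in $C^1_{loc}$ to a smooth solution of
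$$\Delta h=t\gamma\,\partial_ih\,H\,\partial_ih\quad\text{on }\mathbb R^4$$
with $C^{-1}I\leq h\leq CI$ and $|dh|(0)=1$. By this equation and the analogue of (\ref{inverse}), $v^Thv$ and $v^THv$ are bounded subharmonic functions for every $v$. The means of such a function over balls about $0$ tend to its supremum as the radius tends to infinity. Hence the means of $h$ and $H$ tend to constant matrices $h_\infty$ and $H_\infty$, with $h\leq h_\infty$ and $H\leq H_\infty$ everywhere. These inequalities show that the means of $|h-h_\infty|$ and $|H-H_\infty|$ tend to $0$, so $H_\infty=h_\infty^{-1}$. But then $H\leq H_\infty$ says that $h\geq h_\infty$. Thus $h$ is constant, a contradiction.

\medskip
We can therefore choose $C$ so that all positive definite solutions lie in the open subset
$$\mathcal O:=\{h:\ C^{-1}I<h<CI,\ |dh|<C\}$$
of the space of symmetric matrix functions of class $C^1$. They are the fixed points of the compact homotopy
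$$h\mapsto(-\Delta+2\kappa J)^{-1}(R_t-t\gamma\,\partial_ih\,H\,\partial_ih)$$
defined on $\overline{\mathcal O}$. At $t=0$ this map is constant. Its value is positive definite by the maximum principle, and so lies in $\mathcal O$. The Leray--Schauder degree is thus $1$, and there is a solution at $t=1$.
\end{proof}

\subsection{Weitzenb\"ock formula}

For a triple $x=(x_1,x_2,x_3)$ of vectors in an inner product space, put $|x|^2=\sum_a|x_a|^2$ and
$$T_c(x):=-2\langle x_a,x_b\rangle,\qquad T(x):=\sum_cT_c(x)=|x|^2-|x_1+x_2+x_3|^2.$$
Let $\phi=\sum_a\sigma_a\otimes\phi_a$ be a section of $\Lambda^+\otimes E$ or of $\Lambda^+\otimes\Lambda^2E$. Write $\nabla\phi=\sum_a\sigma_a\otimes(\nabla\phi)_a$, and define a triple $\dot\phi$ of bundle-valued 1-forms and a real 1-form $\mathbf j(\phi)$ by
$$\dot\phi_a:=I_a(\nabla\phi)_a,\qquad\mathbf j(\phi):=\sum_cI_c\big(\langle\phi_a,(\nabla\phi)_b\rangle-\langle\phi_b,(\nabla\phi)_a\rangle\big).$$
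The form $\mathbf j(\phi)$ does not depend on the oriented frame. On $\Lambda^2E$ we use the norm $|v\wedge v'|^2=|v|^2|v'|^2-\langle v,v'\rangle^2$, and $K_c$ acts as a derivation.

\begin{Lemma}\label{lemW}
We have
$$\dv\mathbf j(\phi)=T(\dot\phi)+2J|\phi|^2-2\langle W^+\phi,\phi\rangle-2\sum_c\langle\phi_a,K_c\phi_b\rangle.$$
\end{Lemma}

\begin{proof}
The first-order terms of $\dv\mathbf j(\phi)$ are
\begin{equation}\label{Tc}
2\langle(\nabla\phi)_a,I_c(\nabla\phi)_b\rangle=T_c(\dot\phi).
\end{equation}
Since $I_c$ is skew, the second derivatives contribute only curvature. By (\ref{flat}), the curvature of the twisting bundle gives
$$\sum_c(I_c)_{ij}\langle\phi_a,F_{ij}\phi_b\rangle=-2\sum_c\langle\phi_a,K_c\phi_b\rangle.$$
The curvature of $\Lambda^+$ gives $\langle\mathcal R\phi,\phi\rangle$, where $\mathcal R$ is a symmetric endomorphism of $\Lambda^+$ independent of the twisting bundle. To identify it, take an ordinary self-dual form $\phi$. Then $\sum_a\dot\phi_a=\sqrt2\,\delta\phi$, so integration gives
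$$\int_M\langle\mathcal R\phi,\phi\rangle=\int_M(|d\phi|^2+|\delta\phi|^2-|\nabla\phi|^2).$$
The standard formula $d\delta+\delta d=\nabla^*\nabla-2W^++\frac s3$ on $\Lambda^+$ now shows that $\mathcal R=2J-2W^+$.
\end{proof}

\subsection{Pointwise estimate}

The Weitzenb\"ock formula for $\omega$ produces a commutator term slightly larger than Lemma \ref{lemmatrix} can absorb. We correct this by adding a small multiple of the formula for the section
$$\psi:=\sum_c\sigma_c\otimes(\omega_a\wedge\omega_b)$$
of $\Lambda^+\otimes\Lambda^2E$. The next lemma is local and does not use the sign of $J$.

\begin{Lemma}\label{lempoint}
Suppose that $|\omega|=1$ and $V=\sum_a\omega_a\otimes\omega_a$ on an open set. Put
$$\rho:=\Big(2-\sqrt3+\frac18|\psi|^2\Big)^{1/2},\qquad\theta:=\mathbf j(\omega)-2\langle B\omega,\omega\rangle+\frac1{16}\,\mathbf j(\psi).$$
Then on this set
$$\frac23|W^+|^2+\kappa\dv\theta\geq\frac34|V|^2-\frac{32}9|K|^2+\kappa\big(|d\rho|^2+J\rho^2\big).$$
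\end{Lemma}

\begin{proof}
Fix a point, and choose the frame $\sigma_a$ so that $\omega_1,\omega_2,\omega_3$ are orthogonal there. Put
$$m_a:=|\omega_a|^2,\qquad e:=\sum_cm_am_b,\qquad e':=e-9m_1m_2m_3.$$
Then $\sum_am_a=1$, $|\psi|^2=e$ and $\langle V\omega,\omega\rangle=|V|^2=1-2e$. We have $0\leq e'\leq e\leq\frac13$ and $3m_1m_2m_3\leq e^2$, and therefore
\begin{equation}\label{variance}
\sum_cm_am_b(m_a-m_b)^2=e-4e^2+3m_1m_2m_3\leq\min\Big(e',\frac1{12}\Big).
\end{equation}

\medskip
\noindent\emph{Step 1: the divergence of $\theta$.} Define triples of $E$-valued 1-forms by
$$x_a:=\dot\omega_a,\qquad y_a:=I_a(B\omega_a),\qquad z_a:=x_a-y_a+y_b+y_c.$$
The forms $\omega^k$ are coclosed and the trivial connection is $\nabla+B$, so $\sum_a(x_a+y_a)=0$. It follows that
\begin{equation}\label{zrel}
\sum_az_a=0,\quad x_a+x_b=-z_c-2y_c,\quad x_a-x_b=z_a-z_b+2(y_a-y_b),
\end{equation}
and that
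$$T(x)-T(y)=|x|^2-|y|^2,\qquad|x-2y|^2=|z|^2+3|y|^2-3T(y).$$
By the definition of $K_c$ and the orthogonality of the $\omega_a$,
\begin{equation}\label{KT}
2\langle\omega_a,K_c\omega_b\rangle=T_c(y),\qquad2\langle\psi_a,K_c\psi_b\rangle=m_cT_c(y).
\end{equation}
By (\ref{defV}),
$$\dv\langle B\omega,\omega\rangle=\kappa(J-|V|^2)-\kappa^{-1}|y|^2+2\langle x,y\rangle.$$
Combining these identities with Lemma \ref{lemW} for $\omega$ and $\psi$, we obtain
\begin{equation}\label{divtheta}
\dv\theta=Q+2\kappa|V|^2+|d\rho|^2+J\rho^2-2\sum_cw_c\nu_c,
\end{equation}
where $w_c:=\langle W^+\sigma_c,\sigma_c\rangle$, $\nu_c:=m_c+\frac1{16}m_am_b$, and
\begin{align*}
Q:={}&|z|^2-3T(y)+\Big(\frac4{\sqrt3}-2\Big)|y|^2\\
&+\frac1{16}\Big(T(\dot\psi)-\sum_cm_cT_c(y)\Big)-|d\rho|^2.
\end{align*}

For $k,l\in\{1,2,3\}$ let $z_{kl}:=m_l^{-1/2}\langle z_k,\omega_l\rangle$, with $z_{kl}:=0$ if $m_l=0$, and define $x_{kl}$ and $y_{kl}$ in the same way. By Bessel's inequality $\sum_{k,l}|z_{kl}|^2\leq|z|^2$, and likewise for $y$.

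\medskip
\noindent\emph{Step 2: the term $T(\dot\psi)$.} We claim that
\begin{equation}\label{step2}
T(\dot\psi)\geq\sum_cm_cT_c(x)-\sum_{k\neq l}|z_{kl}|^2.
\end{equation}
Consider the 1-forms
$$\xi_{kl}:=\langle(\nabla\omega)_k,\omega_l\rangle,\qquad P_{kl}:=I_lI_k\xi_{kl}=I_l\langle x_k,\omega_l\rangle.$$
Since $|\omega|$ is constant, $\sum_kP_{kk}=-\sum_k\xi_{kk}=0$. Insert
$$(\nabla\psi)_c=(\nabla\omega)_a\wedge\omega_b+\omega_a\wedge(\nabla\omega)_b$$
in (\ref{Tc}). This gives
\begin{align*}
\tfrac12\big(T_c(\dot\psi)-m_cT_c(x)\big)
&=-\langle\xi_{ba},I_c\xi_{cc}\rangle-\langle\xi_{cc},I_c\xi_{ab}\rangle\\
&\qquad+\langle\xi_{bc},I_c\xi_{ac}\rangle+\langle\xi_{ca},I_c\xi_{cb}\rangle\\
&=-\langle P_{cc},P_{ab}+P_{ba}\rangle+\langle P_{ac},P_{bc}\rangle-\langle P_{ca},P_{cb}\rangle.
\end{align*}
Summing over $c$ and using $\sum_kP_{kk}=0$, we find
$$T(\dot\psi)-\sum_cm_cT_c(x)=\sum_c\big(|P_{cc}+P_{ac}+P_{bc}|^2-|P_{cc}-P_{ca}-P_{cb}|^2\big).$$
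By (\ref{zrel}) we have $z_a=-x_b-x_c-2y_a$, so that
$$I_b\langle z_a,\omega_b\rangle=-P_{bb}-P_{cb}-2I_bI_a\langle B\omega_a,\omega_b\rangle.$$
Add the same identity with $a$ and $b$ exchanged. The terms containing $B$ cancel, because $B$ is self-adjoint and $I_a,I_b$ anticommute. Thus
$$P_{cc}-P_{ca}-P_{cb}=\sqrt{m_b}\,I_bz_{ab}+\sqrt{m_a}\,I_az_{ba}.$$
As $m_a+m_b\leq1$, the squared norm of this 1-form is at most $|z_{ab}|^2+|z_{ba}|^2$. This proves (\ref{step2}).

\medskip
\noindent\emph{Step 3: the term $|d\rho|^2$.} Differentiating $|\psi|^2=\frac12(1-\sum_{k,l}\langle\omega_k,\omega_l\rangle^2)$ gives
$$d|\psi|^2=-2\sum_am_a\xi_{aa}=-2\sum_a(m_a-|V|^2)\xi_{aa}.$$
Here $|\xi_{aa}|^2=m_a|x_{aa}|^2$, and $\sum_am_a(m_a-|V|^2)^2$ equals the left side of (\ref{variance}). Hence $|d|\psi|^2|^2\leq\frac13\sum_a|x_{aa}|^2$. Since $768(2-\sqrt3)>205$, we get
$$|d\rho|^2=\frac{|d|\psi|^2|^2}{256\rho^2}\leq\frac1{205}\sum_a|x_{aa}|^2.$$
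Now $x_{aa}=z_{aa}+y_{aa}-y_{ba}-y_{ca}$ and $205=16+3\cdot63$. The Cauchy--Schwarz inequality yields
\begin{equation}\label{step3}
|d\rho|^2\leq\frac1{16}\sum_a|z_{aa}|^2+\frac1{63}|y|^2.
\end{equation}

\medskip
\noindent\emph{Step 4: a lower bound for $Q$.} By (\ref{step2}) and (\ref{step3}),
$$Q\geq\frac1{16}\sum_cm_c\big(15|z|^2+T_c(x)-T_c(y)\big)-3T(y)+\Big(\frac4{\sqrt3}-2-\frac1{63}\Big)|y|^2.$$
Fix $c$, and write $z'=z_a-z_b$ and $y'=y_a-y_b$. We have $|z|^2=\frac32|z_c|^2+\frac12|z'|^2$ and $T_c(x)=\frac12|x_a-x_b|^2-\frac12|x_a+x_b|^2$. So (\ref{zrel}) gives
\begin{align*}
15|z|^2+T_c(x)&=22|z_c|^2-2\langle z_c,y_c\rangle-2|y_c|^2+8|z'|^2+2\langle z',y'\rangle+2|y'|^2\\
&\geq-\frac{45}{22}|y_c|^2+\frac{15}8|y'|^2,
\end{align*}
where $|y'|^2=|y_a|^2+|y_b|^2+T_c(y)$. Because
$$\frac4{\sqrt3}-2-\frac1{63}+\frac{15}{128}>0.41,\qquad\frac{15}{128}+\frac{45}{352}<\frac14,$$
we conclude that
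$$Q\geq\sum_a\lambda_a|y_a|^2-\sum_c\Big(3-\frac7{128}m_c\Big)T_c(y),\qquad\lambda_a:=0.41-\frac{m_a}4.$$
Expanding $|\sum_a\sqrt{\lambda_a}\,y_a|^2\geq0$, we arrive at
\begin{equation}\label{step4}
Q\geq-\sum_ct_cT_c(y),\qquad t_c:=3-\frac7{128}m_c-\sqrt{\lambda_a\lambda_b}>0.
\end{equation}

\medskip
\noindent\emph{Step 5: the coefficients $t_c$.} We claim that
\begin{equation}\label{step5}
\sum_ct_c^2m_am_b\leq\frac{64}9\Big(e+\frac{47}{768}e'\Big).
\end{equation}
All decimals below are exact. From $\lambda_a+\lambda_b\geq0.57$ and $\lambda_a\lambda_b\geq0.41\cdot0.16>\frac1{16}$ we get $(\sqrt{\lambda_a}+\sqrt{\lambda_b})^2>1.07$. Hence
$$\sqrt{\lambda_a\lambda_b}=\frac{\lambda_a+\lambda_b}2-\frac{(\lambda_a-\lambda_b)^2}{2(\sqrt{\lambda_a}+\sqrt{\lambda_b})^2}\geq0.285+\frac{m_c}8-0.03(m_a-m_b)^2,$$
and so
$$t_c\leq\bar t_c:=2.715-0.165\,m_c+0.03(m_a-m_b)^2.$$
Since $2.55\leq\bar t_c\leq2.75$, we have $\bar t_c^{\,2}\leq5.3\,\bar t_c-7.0125$. By (\ref{variance}),
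$$\sum_c\bar t_cm_am_b\leq2.715\,e-0.055(e-e')+0.03\,e'=2.66\,e+0.085\,e'.$$
Using $e'\leq e$, we obtain
$$\sum_ct_c^2m_am_b\leq7.0855\,e+0.4505\,e'\leq7.11\,e+0.43\,e',$$
which implies (\ref{step5}).

\medskip
\noindent\emph{Step 6: conclusion.} As $K_c$ is skew-adjoint, (\ref{KT}) gives $|T_c(y)|\leq\sqrt{2m_am_b}\,|K_c|$. By (\ref{step4}) and (\ref{step5}),
\begin{equation}\label{finalQ}
\kappa Q+\frac{32}9|K|^2\geq-\frac{27}{256}\sum_ct_c^2m_am_b\geq-\frac34\Big(e+\frac{47}{768}e'\Big).
\end{equation}
Since $\sum_cw_c=0$ and $\sum_cw_c^2\leq|W^+|^2$, we also have
\begin{align}
\frac23|W^+|^2-2\kappa\sum_cw_c\nu_c&\geq-\frac38\sum_c(\nu_a-\nu_b)^2\nonumber\\
&=-\frac34\Big(1-3e-\frac{e'}{16}+\frac{e^2-3m_1m_2m_3}{256}\Big)\nonumber\\
&\geq-\frac34\Big(1-3e-\frac{47}{768}e'\Big),\label{finalW}
\end{align}
where the last line uses $e^2\leq e/3$. The final members of (\ref{finalQ}) and (\ref{finalW}) add up to $-\frac34(1-2e)=-\frac34|V|^2$. Multiplying (\ref{divtheta}) by $\kappa$ and using $2\kappa^2=\frac32$, we get the lemma.
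\end{proof}

\subsection{Main proof}

\mbox{}

\medskip
\textbf{\underline{Proof of (i)}}

We may assume that $n\geq1$ and $\D>0$. Take $h$ from Lemma \ref{lemexist}, and put
$$u:=|\omega|^p,\qquad M^\circ:=\{\omega\neq0\}.$$
On $M^\circ$ make the change (\ref{conf}). The forms $\omega^k$ remain harmonic, and the new norm of $\omega$ is $u^{\kappa-2}|\omega|=1$. By (\ref{confV}) and (\ref{vortex}), Lemma \ref{lempoint} applies to $(\hat g,\hat h)$. Let $\rho$ and $\theta$ be the resulting function and 1-form, and set
$$\varphi:=\rho u,\qquad\Theta:=\theta+\rho^2d\log u.$$
We have
$$u^4\big(|d\rho|^2_{\hat g}+\hat J\rho^2\big)=|d\varphi|^2+J\varphi^2-\dv(\rho^2u\,du).$$
So the inequality of Lemma \ref{lempoint}, multiplied by $u^4$ and written in terms of $(g,h)$, becomes
\begin{equation}\label{global}
\frac23|W^+|^2+\kappa\dv(u^2\Theta)\geq\frac34|V|^2-\frac{32}9|K|^2+\kappa\big(|d\varphi|^2+J\varphi^2\big)
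\end{equation}
on $M^\circ$.

We check that the zeros of $\omega$ give no boundary term. Put $G:=1+|\nabla\omega|/|\omega|$. The connections of $(g,h)$ and $(\hat g,\hat h)$ differ by terms of size $O(|d\log u|)=O(G)$. Hence, in the metric $g$,
$$|\Theta|\leq CG,\qquad|d\varphi|\leq CuG.$$
If $f$ is a component of $\omega$ in a smooth local trivialization and $\zeta\geq0$ is a cutoff function supported there, then
$$\int_M\frac{\zeta|df|^2}{1+f^2/\epsilon^2}=-\epsilon\int_M\arctan(f/\epsilon)\dv(\zeta\,df)\leq C\epsilon.$$
Thus $\int_{\{|\omega|\leq\epsilon\}}|\nabla\omega|^2\leq C\epsilon$ for $0<\epsilon\leq1$. Summing over dyadic ranges of $|\omega|$ and using $2p>1$, we get
$$\int_{M^\circ}u^2G^2<\infty.$$
Let $\eta_\epsilon=\eta(|\omega|/\epsilon)$, where $\eta:\mathbb R\to[0,1]$ is smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Then $|d\eta_\epsilon|\leq CG$, and so
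$$\int_Mu^2\big(|d\eta_\epsilon||\Theta|+|d\eta_\epsilon|^2\big)\leq C\int_{\{0<|\omega|\leq2\epsilon\}}u^2G^2\longrightarrow0.$$
In particular $\varphi$, extended by zero, is the limit of $\eta_\epsilon\varphi$ in $L^2_1(M)$.

Multiply (\ref{global}) by $\eta_\epsilon$, integrate, and let $\epsilon\to0$. Outside $M^\circ$ we have $V=0$, $\varphi=0$ and $d\varphi=0$ almost everywhere, so the right side of (\ref{global}) is nonpositive there. We may therefore extend the integrals to all of $M$, and Lemma \ref{lemmatrix} gives
\begin{equation}\label{almost}
\frac23\W_+\geq n\D+\kappa\int_M(|d\varphi|^2+J\varphi^2).
\end{equation}
Since $V\geq0$ and $\tr V=u^2$, we have $\varphi^2\geq(2-\sqrt3)|V|$. Also $\int_M|V|^2\geq\frac43n\D$ by Lemma \ref{lemmatrix}, and $Y\geq\sqrt{48\D}$ by (\ref{DY}). Hence
$$\int_M(|d\varphi|^2+J\varphi^2)\geq\frac Y6\Big(\int_M\varphi^4\Big)^{1/2}\geq\frac43(2-\sqrt3)\sqrt n\,\D.$$
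Substituting this in (\ref{almost}) proves (i).

\medskip
\textbf{\underline{Proof of (ii)}}

If $\pi_1(M)$ is infinite, the assertion is $\D\leq0$, which is Theorem \ref{thCGY} (i). Otherwise let $(\tilde M,\tilde g)$ be the universal cover and $n=b_2^+(\tilde M)$. When $b_1=0$ we have $1+b_2^+=\frac12(\chi+\tau)$, so
$$1+n=|\pi_1(M)|(1+b_2^+(M))\geq2.$$
The invariants $\W_+$, $\chi$ and $\tau$ are multiplicative. By (\ref{defD}), the inequality to be proved is thus equivalent to
\begin{equation}\label{cover}
\W_+(\tilde M,[\tilde g])\geq\frac{3n+1}2\,\D(\tilde M,[\tilde g]).
\end{equation}
For $n=1$ this is Theorem \ref{thGur}, which also describes the case of equality.

For $n\geq2$ we claim that (\ref{cover}) is strict. If $\D>0$, this follows from (i), because $(2\sqrt3-3)\sqrt2>\frac12$. If $\D\leq0$, it follows from $\W_+>0$: a metric with $s>0$ and $W^+\equiv0$ has $b_2^+=0$ by the Weitzenb\"ock formula. Finally, a K\"ahler--Einstein surface of positive scalar curvature has $b_2^+=1$, so it always gives equality. This completes the proof.

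\section{Application and examples}\label{secapp}

\subsection{Application to Einstein metrics}

Li, Miao and Zhang \cite[Section 1]{LMZ} expect $\CP^2$ to have the largest volume among 4-manifolds other than $S^4$ with $\Ric_g\geq3g$. We confirm this for Einstein metrics, and find the next volume as well.

\begin{Corollary}
Let $(M,g)$ be a closed connected Riemannian 4-manifold with $\Ric_g=3g$ and $\Vol(g)\geq\frac{16}9\pi^2$. Then $(M,g)$ is isometric to the standard $S^4$, $\CP^2$ or $S^2\times S^2$, whose volumes in this normalization are $\frac83\pi^2$, $2\pi^2$ and $\frac{16}9\pi^2$.
\end{Corollary}

\begin{proof}
Bishop's inequality for the universal cover shows that $M$ is simply connected. By (\ref{GB}), $\D=3\Vol(g)\geq\frac{16}3\pi^2$, so Lemma \ref{lemsc} applies. In case (c), $g$ is the product metric by Obata's uniqueness theorem \cite{Ob}.

In cases (a) and (b), orient $M$ so that $b_2^+=0$. Then $2\chi+3\tau\leq4$. An Einstein metric has $\delta W^+=0$, so if $W^+\not\equiv0$, Theorem \ref{thGur} would give $\D\leq\frac83\pi^2$. Thus $W^+\equiv0$. By Hitchin's theorem \cite[Theorem 13.30]{Be}, the only half conformally flat Einstein manifolds of positive scalar curvature are the standard $S^4$ and $\CP^2$.
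\end{proof}

\subsection{Application to orbifolds}

We consider orbifolds with isolated singularities. As in \cite{Sung}, $\chi_{orb}$ and $\tau_{orb}$ are defined by the usual curvature integrals, and $\pi_1^{orb}$ is the deck group of the universal orbifold cover.

\begin{Corollary}
Let $(M,g)$ be a closed connected oriented Riemannian 4-orbifold with $Y(M,[g])>0$ and finite $\pi_1^{orb}(M)$. Suppose that its universal orbifold cover $\tilde M$ is neither the smooth manifold $S^4$ nor a smooth manifold homeomorphic to $\CP^2$. Then
$$\W_+(M,[g])\geq2\pi^2(2\chi_{orb}(M)+3\tau_{orb}(M))-\frac{16\pi^2}{3|\pi_1^{orb}(M)|},$$
with equality iff $\tilde M$ is conformal to the standard $S^2\times S^2$.
\end{Corollary}

\begin{proof}
If $\tilde M$ has a singular point with group $\Gamma$, then \cite[Theorem 1.4 (i)]{Sung} gives the inequality with $8\pi^2/|\Gamma|\leq4\pi^2$ in place of $\frac{16}3\pi^2$. Otherwise apply Theorem \ref{thA} (ii) to $\tilde M$ and divide by $|\pi_1^{orb}(M)|$.
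\end{proof}

\subsection{Comparison with the earlier bounds}

\begin{Example}
Let $M$ be $k(S^2\times S^2)$ or $k\CP^2\#k\overline{\CP}{}^2$ with $k\geq2$, and let $Y(M,[g])>0$. Theorems \ref{thGur} and \ref{thSung} bound $\W(M,[g])$ from below by $\frac{32}3\pi^2(k+1)$ and $16\pi^2k$, and the first number is at most the second. Theorem \ref{thA} gives
$$\W(M,[g])>16\pi^2k+\frac{16}3\pi^2.$$
\end{Example}

\section{Final remarks}

The constants of Theorem \ref{thA} cannot be lowered, but they are attained only when $|\pi_1(M)|\leq2$. We have not determined the best bound for a given larger finite group. Our argument also does not identify the smooth structure in case (b) of Lemma \ref{lemsc}, which is why part (ii) excludes the whole homeomorphism type of $\CP^2$.

We do not claim that the coefficient in Theorem \ref{thB} (i) is optimal. Gursky's inequality reads $\W_+\geq2\D$, and it is natural to ask whether $\W_+\geq2b_2^+\D$ whenever $Y>0$. For simply connected manifolds this would imply
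$$\D\leq4\pi^2\,\frac{b_2+2}{b_2+1},$$
and the first three values of the right side are $8\pi^2$, $6\pi^2$ and $\frac{16}3\pi^2$.

\end{document}
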